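\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{claim*}{Claim}

\begin{document}

\title[Irrational VC Density]{Irrational Vapnik-Chervonenkis Density in O-minimal and Strongly Minimal Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

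\begin{abstract}
We construct semialgebraic families whose Vapnik-Chervonenkis (VC) density is irrational. This answers a question of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko, already for o-minimal and for strongly minimal theories. The densities are computed exactly, by means of a sharp sum-product theorem of Brunn-Minkowski type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
The VC density of a family of sets is the exponent with which the number of its traces on a finite set grows. Assouad \cite{Assouad} showed that for abstract set systems this exponent can be any real number $r\geq 1$. Families defined by a formula in a theory without the independence property (an NIP theory) are much more constrained. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko began the systematic study of their densities in \cite{ADHMS}. Besides proving upper bounds, they asked whether the VC density of a formula in an NIP theory must be rational \cite[Section~4.3]{ADHMS}. They expected a negative answer, but the candidate they examined, the neighborhood relation in a Shelah-Spencer random graph, turned out to have integral density.

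In this paper we show that the answer is negative in the most classical NIP structures, the fields of real and of complex numbers. The examples are quadric hypersurfaces whose coefficients are, up to sign, powers of one transcendental number.

\subsection{VC density of formulas}
Let $\varphi(x;y)$ be a formula and $M$ an infinite structure. The \emph{shatter function} $\pi_\varphi(N)$ is the largest number of sets of the form $\{a\in A: M\models\varphi(a;b)\}$, $b\in M^{\abs y}$, obtained from a single $N$-element set $A\subseteq M^{\abs x}$. The \emph{VC density} of $\varphi$ is
$$\vc(\varphi)=\limsup_{N\to\infty}\frac{\log\pi_\varphi(N)}{\log N}.$$
It depends only on the theory of $M$.

One has $\vc(\varphi)\leq\abs y$ in weakly o-minimal theories \cite{ADHMS} and in algebraically closed valued fields \cite{BP}. Exact values are harder to obtain. The variant of VC density in which $A$ is taken from an indiscernible sequence is always an integer \cite{GH}. In \cite[Section~4.2]{ADHMS}, point-line incidences are used to produce a formula of density $\frac43$ in fields of characteristic zero, and $\frac32$ in algebraically closed fields of positive characteristic. That construction links VC density to the Zarankiewicz problem for definable hypergraphs. Upper bounds for this problem are known for semialgebraic hypergraphs \cite{Do,FPSSZ,TY}, and nearly optimal ones for semilinear hypergraphs \cite{BCSTT}. The exponents in all these results are rational. We know of no earlier semialgebraic problem of this kind whose exponent has been shown to be irrational.

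\subsection{Irrational values}
Here is our main result.

\begin{theorem}\label{thm:main}
For every integer $d\geq1$ there are an integer $k$ and a quantifier-free formula $\varphi(x;y,z)$ in the language of rings, with $\abs z=1$, which have the following property. If $F$ is a field of characteristic zero and $t\in F^\times$, then in $F$,
$$\vc\big(\varphi(x;y,t)\big)=
\begin{cases}
k-1+\dfrac{d}{2d+1+2\sqrt d}&\text{if $t$ is transcendental over $\bQ$,}\\[3mm]
k-1+\dfrac{d}{2d+1}&\text{if $t$ is algebraic over $\bQ$.}
\end{cases}$$
\end{theorem}

For instance, some semialgebraic family over $\bR$ has a VC density with fractional part $2/(5+2\sqrt2)$. In many standard theories no parameter is needed:

\begin{corollary}\label{cor:theories}
In each of the following NIP theories, every real quadratic field is generated by the VC density of a formula without parameters:
\begin{enumerate}
\item the strongly minimal theory of the field $\bC$ with a constant for $\pi$;
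\item the o-minimal theories of the field $\bR$ with a constant for $\pi$, and of the real exponential field;
\item the theories $\operatorname{RCVF}$ of real closed valued fields and $\operatorname{ACVF}_{(0,0)}$ of algebraically closed valued fields of residue characteristic zero;
\item the theory of differentially closed fields of characteristic zero.
\end{enumerate}
\end{corollary}

Both statements follow from the solution of a Zarankiewicz problem. For a set $X\subseteq F^{n_1}\times\cdots\times F^{n_k}$ put
$$\Pi_X(N)=\max\big\{\abs{X\cap(V_1\times\cdots\times V_k)}: V_i\subseteq F^{n_i},\ \abs{V_i}\leq N\big\}.$$

\begin{theorem}\label{thm:quadric}
For every $d\geq 1$ there is a quadratic polynomial over $\bZ[z]$, in $k$ blocks of variables for some $k\geq 2$, with the following property. Let $F$ be a field of characteristic zero, let $t\in F^\times$, and let $X_t$ be the zero set obtained by setting $z=t$. Put
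$$\kappa=\begin{cases}(1+1/\sqrt d\,)^2&\text{if $t$ is transcendental,}\\ 1+1/d&\text{if $t$ is algebraic,}\end{cases}\qquad\quad\theta=\frac{\kappa}{1+\kappa}.$$
Then $X_t$ contains no product of $k$ two-element sets, and
$$N^{k-\theta-o(1)}\leq\Pi_{X_t}(N)\leq C\,N^{k-\theta}(1+\log N)^C,$$
where $C$ depends only on $d$.
\end{theorem}

The square root has a simple origin. Let $t$ be transcendental and $\lambda$ large, and let
\begin{equation}\label{eq:box}
\mathcal B(r)=\Big\{\sum_{0\leq i<r\lambda}z_it^i:\ z_i\in\bZ,\ \abs{z_i}\leq e^{r\lambda}\Big\}.
\end{equation}
The logarithm of $\abs{\mathcal B(r)}$ is asymptotic to the area of a square of side $r\lambda$. Adding elements of such sets hardly changes the side, whereas multiplying them adds the sides. So sets of sizes $N^\alpha$ and $N^\beta$ can have their products in an approximate additive group of size about $N^{(\sqrt\alpha+\sqrt\beta)^2}$ which is almost invariant under multiplication by $t$.

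Most of the work goes into proving that this exponent cannot be lowered, for arbitrary finite sets, even if only a small proportion of the products is constrained (Theorem~\ref{thm:sumproduct}). The expansion of numbers in powers of $t$ accounts for one direction of the square. The Szemer\'edi-Trotter Theorem, applied to the coefficients, accounts for the other. The loss in Theorem~\ref{thm:sumproduct} is polynomial in the doubling constant and in the proportion. This is what allows a single hypersurface to attain the irrational exponent exactly.

Sets of integer polynomials in a transcendental number were used by Konyagin and \L aba \cite{KL} to make $A+tA$ small, and Conlon and Lim \cite{CL} proved the matching lower bound. Those results concern sums only, but they are the closest precedent we know for Theorem~\ref{thm:sumproduct}. The use of the Szemer\'edi-Trotter Theorem for sum-product estimates goes back to Elekes \cite{Elekes}.

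\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects tools from additive combinatorics and introduces the profile of an element of a finite set of Laurent series. Section~\ref{sec:BM} contains two elementary inequalities of Brunn-Minkowski type. In Section~\ref{sec:incidences} we prove an incidence theorem for profiles, and in Section~\ref{sec:sumproduct} we combine these results to obtain the sum-product theorem. In Section~\ref{sec:quadrics} we define the quadrics and prove the statements above.

\subsection{Notations and conventions}
We write $[n]=\{1,\dots,n\}$ and $u_+=\max\{u,0\}$. Logarithms are natural, and random variables take finitely many values. For an integer $m\geq 1$, $mS$ is the $m$-fold sumset of $S$, while $tS=\{ts:s\in S\}$. A \emph{weight} is a finitely supported function $f\colon\bZ\to[0,\infty)$. We write $\norm f=\sum_i\abs{f(i)}$ and $\norm f_\infty=\max_i \abs{f(i)}$, also for differences of weights. Up to the end of Section~\ref{sec:incidences}, implied constants are absolute.

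\section{Sumsets, Entropy, and Profiles}\label{sec:prelim}

\noindent
In this section we state the results from the literature that we use. We then record two simple entropy estimates, and use one of them to find a large regularly branching subset in a set of Laurent series with small doubling.

\subsection{Incidences and sumsets}
We need the complex Szemer\'edi-Trotter Theorem.

\begin{theorem}[T\'oth \cite{Toth}, Zahl \cite{Zahl}]\label{thm:ST}
There is a constant $c_0\geq1$ such that $m$ points and $n$ lines in $\bC^2$ have at most $c_0\big((mn)^{2/3}+m+n\big)$ incidences.
\end{theorem}

The first two parts of the next theorem are the Pl\"unnecke-Ruzsa inequality and the Balog-Szemer\'edi-Gowers Theorem; see \cite{TV}. The third is the weak polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao \cite[Theorem~1.3]{GGMT}, applied in the free abelian group generated by $S$.

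\begin{theorem}\label{thm:additive}
Let $S\subseteq\bC$ be finite and non-empty, and let $K\geq3$.
\begin{enumerate}
\item If $\abs{S+S}\leq K\abs S$, then $\abs{mS-nS}\leq K^{m+n}\abs S$ for all $m,n\geq 1$.
\item If $s_1+s_2=s_3+s_4$ has at least $\abs S^3/K$ solutions in $S$, then some $S'\subseteq S$ satisfies $\abs{S'}\geq K^{-O(1)}\abs S$ and $\abs{S'+S'}\leq K^{O(1)}\abs{S'}$.
\item If $\abs{S+S}\leq K\abs S$, then some $S'\subseteq S$ with $\abs{S'}\geq K^{-O(1)}\abs S$ lies in a coset of a $\bQ$-linear subspace of $\bC$ of dimension $O(\log K)$.
\end{enumerate}
\end{theorem}

The following consequence of (2) is a form of the flattening argument of Bourgain and Gamburd \cite{BG}.

\begin{lemma}\label{lem:flattening}
Let $\mu\neq0$ be a finitely supported non-negative function on $\bC$ of total mass at most $1$. Suppose $\norm{\mu*\mu}_2\geq\norm\mu_2/K$, where $K\geq3$. Then there is a finite set $S$ with
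$$\abs{S+S}\leq K^{O(1)}\abs S,\qquad\abs S\leq K^{O(1)}\norm\mu_2^{-2},\qquad\mu(S)\geq K^{-O(1)}.$$
\end{lemma}
\begin{proof}
Put $\lambda=\norm\mu_2^2$. Let $\mu_1$ and $\mu_3$ be the restrictions of $\mu$ to the sets where $\mu>8K\lambda$ and $\mu<\lambda/(64K^2)$, respectively, and let $\mu_2=\mu-\mu_1-\mu_3$. Then $\norm{\mu_1}_1\leq1/(8K)$ and $\norm{\mu_3}_2\leq\norm\mu_2/(8K)$. Since $\mu*\mu-\mu_2*\mu_2=(\mu_1+\mu_3)*(\mu+\mu_2)$, Young's inequality gives $\norm{\mu_2*\mu_2}_2\geq\norm\mu_2/(2K)$.

Hence $s_1+s_2=s_3+s_4$ has at least $K^{-O(1)}\lambda^{-3}$ solutions in $T=\supp\mu_2$. In particular $\abs T\geq K^{-O(1)}/\lambda$. Also $\abs T\leq64K^2/\lambda$. Now take $S\subseteq T$ as in Theorem~\ref{thm:additive},~(2).
\end{proof}

\subsection{Entropy}
For random variables $X$, $Y$ let $\iota(X\mid Y)$ be the random variable which equals $-\log\bP(X=x\mid Y=y)$ on the event $(X,Y)=(x,y)$. Its mean is the conditional entropy $H(X\mid Y)$, and $\iota(X,X'\mid Y)=\iota(X\mid Y)+\iota(X'\mid X,Y)$.

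\begin{lemma}\label{lem:information}
Suppose $Y$ is a function of $Y'$.
\begin{enumerate}
\item $\bE\big(\iota(X\mid Y')-\iota(X\mid Y)\big)_+\leq1$.
\item If $X$ takes at most $e^m$ values for each value of $Y'$, then
$$\bE\big(m-\iota(X\mid Y)\big)_+\leq m-H(X\mid Y')+2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\iota=\iota(X\mid Y)$ and $\iota'=\iota(X\mid Y')$. Conditioning on $Y'$ and summing over the values of $X$ gives $\bE e^{\iota'-\iota}\leq1$, and in (2) also $\bE e^{\iota'-m}\leq1$. Now use $u_+\leq e^u$ and
$(m-\iota)_+\leq(m-\iota')+(\iota'-m)_++(\iota'-\iota)_+$.
\end{proof}

\subsection{Profiles}
For $x=\sum_ix_i\tau^i$ in the Laurent series field $\bC(\!(\tau)\!)$ put $x_{<i}=\sum_{j<i}x_j\tau^j$ and $x_{\geq i}=x-x_{<i}$. Let $X\subseteq\bC(\!(\tau)\!)$ be finite and non-empty. Given a weight $f$, we call $X$ \emph{$f$-bounded} if for each $i$, the coefficient $x_i$ takes at most $e^{f(i)}$ values among the $x\in X$ with a prescribed $x_{<i}$. In this case $\abs X\leq e^{\norm f}$, and every translate of $X$ is $f$-bounded.

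Let $\Lambda(X)$ be the set of $\tau$-adic orders of the non-zero elements of $X-X$. Series of distinct orders are linearly independent. So $\abs{\Lambda(X)}\leq n$ if $X$ lies in a coset of an $n$-dimensional $\bQ$-linear subspace.

The \emph{profile} of $x\in X$ is the integer-valued weight
$$f_x(i)=\left\lceil\log\frac{\abs{\{x'\in X:x'_{<i}=x_{<i}\}}}{\abs{\{x'\in X:x'_{<i+1}=x_{<i+1}\}}}\right\rceil.$$
(Profiles play the role of the branching numbers in discretized sum-product theory; cf.~\cite{Bourgain}.) The logarithms telescope, so
\begin{equation}\label{eq:profile}
\supp f_x\subseteq\Lambda(X),\qquad\log\abs X\leq\norm{f_x}\leq\log\abs X+\abs{\Lambda(X)}.
\end{equation}
The set $X[f]=\{x\in X:f_x=f\}$ is $f$-bounded. Indeed, for uniform $x\in X$, each value of $x_i$ that occurs in $X[f]$ after a given $x_{<i}$ has conditional probability at least $e^{-f(i)}$.

\begin{lemma}\label{lem:popular}
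Suppose $\abs{X+X}\leq e^\eta\abs X$ and $\abs{\Lambda(X)}\leq\eta$, where $\eta\geq1$. Then $\abs{X[h]}\geq e^{-O(\eta)}\abs X$ for some profile $h$.
\end{lemma}
\begin{proof}
Let $x,x'$ be independent and uniform on $X$, and let $y=x+x'$. Put $u_i=\iota(x_i\mid x_{<i})$ and $v_i=\iota(y_i\mid y_{<i})$. We have $u_i=\iota(y_i\mid x_{<i},x')$, so Lemma~\ref{lem:information},~(1) gives $\bE\abs{u_i-v_i}\leq\bE(v_i-u_i)+2$. Therefore
$$\sum_{i\in\Lambda(X)}\bE\abs{u_i-v_i}\leq H(y)-H(x)+2\eta\leq3\eta.$$
The same holds with $x'$ in place of $x$. As $f_x(i)=\lceil u_i\rceil$, we get $\bE\norm{f_x-f_{x'}}\leq7\eta$. So for some fixed $x'$, at least half of the $x\in X$ have $\norm{f_x-f_{x'}}\leq14\eta$. The number of integer vectors on $\Lambda(X)$ of norm at most $14\eta$ is at most $e^{14\eta}\big(\sum_{z\in\bZ}e^{-\abs z}\big)^\eta=e^{O(\eta)}$, and the lemma follows.
\end{proof}

\section{Brunn-Minkowski Inequalities along Chains}\label{sec:BM}

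\noindent
We think of a weight as a planar figure made up of columns. Our first lemma is a discrete Brunn-Minkowski inequality for such figures, in the spirit of \cite{GT,GS}, which uses only a monotone sequence of pairs of columns. It loses one column. The second lemma recovers this loss by superimposing shifted figures, and it gains in addition from any irregularity of the figures.

A \emph{chain} is a finite subset of $\bZ^2$ which is linearly ordered by the product ordering. The map $(i,j)\mapsto i+j$ is injective on a chain.

\begin{lemma}\label{lem:chain}
Let $f$, $g$ be non-zero weights. There is a chain $\Gamma\subseteq\supp f\times\supp g$ such that $\sum_{(i,j)\in\Gamma}\big(f(i)+g(j)\big)$ is at least each of
$$\Big(\sqrt{\norm f-\norm f_\infty}+\sqrt{\norm g}\Big)^2,\qquad\Big(1+\frac{\norm g_\infty}{\norm f_\infty}\Big)\norm f,\qquad\Big(1+\frac{\norm f_\infty}{\norm g_\infty}\Big)\norm g.$$
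\end{lemma}
\begin{proof}
Put $\tilde f=f/\norm f_\infty$ and $\tilde g=g/\norm g_\infty$, and fix $i^*$, $j^*$ with $\tilde f(i^*)=\tilde g(j^*)=1$. We walk from $(\min\supp f,\min\supp g)$ to $(i^*,j^*)$. Suppose we are at $(i,j)\neq(i^*,j^*)$. If $j=j^*$, or if $i\neq i^*$ and $\tilde f(i)\leq\tilde g(j)$, move $i$ to the next element of $\supp f$. Otherwise move $j$ to the next element of $\supp g$. In both cases $\min\{\tilde f(i),\tilde g(j)\}$ is the value at the index being left. Walk down from $(\max\supp f,\max\supp g)$ to $(i^*,j^*)$ by the same rule.

The pairs visited form a chain $\Gamma$ with $\sum_\Gamma\min\{\tilde f(i),\tilde g(j)\}=\norm{\tilde f}+\norm{\tilde g}-1$. Hence
$$\sum_\Gamma\big(f(i)+g(j)\big)\geq\big(\norm f_\infty+\norm g_\infty\big)\left(\frac{\norm f-\norm f_\infty}{\norm f_\infty}+\frac{\norm g}{\norm g_\infty}\right).$$
The first bound follows by the Cauchy-Schwarz inequality, and the other two from $\norm{\tilde f},\norm{\tilde g}\geq1$.
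\end{proof}

Fix an integer $\nu\geq1$, and define the \emph{variation} of a weight $f$ as
$$\var f=\sum_i\abs{f(i)-f(i-\nu)}.$$
Then $2\norm f_\infty\leq\var f\leq2\norm f$ and $\abs{\var f-\var g}\leq2\norm{f-g}$.

\begin{lemma}\label{lem:spreading}
Let $l\geq1$ and let $f_r$ \textup{(}$r\in[2^l]$\textup{)} be weights. There are $v_r\in\{0,\dots,l\}$ such that the weight $U(i)=\max_rf_r(i-v_r\nu)$ satisfies
$$\norm U\geq\min_r\norm{f_r}+2^{-l-1}\max_r\var f_r+\frac{l-1}2\min_r\norm{f_r}_\infty.$$
\end{lemma}
\begin{proof}
Given weights $f$, $g$, put $g^+(i)=g(i-\nu)$. By the triangle inequality and translation invariance, $\norm{f-g}+\norm{f-g^+}\geq\max\{\var f,\var g\}$. So for some $g'\in\{g,g^+\}$,
$$\norm{\max\{f,g'\}}=\tfrac12\big(\norm f+\norm g+\norm{f-g'}\big)\geq\tfrac12\big(\norm f+\norm g\big)+\tfrac14\max\{\var f,\var g\}.$$
Split the $f_r$ into pairs, merge each pair in this way, and repeat until one weight remains. This takes $l$ rounds. The first round raises the average norm by at least $2^{-l-1}\max_r\var f_r$. Each later round raises it by at least $\frac12\min_r\norm{f_r}_\infty$.
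\end{proof}

\section{Incidences among Laurent Series}\label{sec:incidences}

\noindent
Suppose the equation $w'=w+ab$ has nearly as many solutions as the branching of its variables allows. We show that then the branching of $w$ at level $i+j$ is essentially at least the product of the branchings of $a$ at level $i$ and of $b$ at level $j$. The error depends on the pair $(i,j)$, but its sum along any chain is small. (For a multiscale analysis of point-line pairs over $\bR$ with a similar geometry, see \cite{CPZ}.)

\begin{proposition}\label{prop:incidence}
Let $f$, $g$, $h$ be weights and $D\geq\abs{\supp f},\abs{\supp g}$. Let $A,B,S,S'\subseteq\bC(\!(\tau)\!)$ be finite, where $A$ is $f$-bounded, $B$ is $g$-bounded, and $S$, $S'$ are $h$-bounded. Suppose that
$$E=\big\{(a,b,w)\in A\times B\times S:w+ab\in S'\big\}$$
satisfies $\log\abs E\geq\norm f+\norm g+\norm h-D$. Then there are weights $f'\leq f$ and $g'\leq g$ with $\norm{f-f'},\norm{g-g'}=O(D)$ such that for every chain $\Gamma\subseteq\supp f'\times\supp g'$,
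$$\sum_{(i,j)\in\Gamma}\big(f'(i)+g'(j)\big)\leq\sum_{(i,j)\in\Gamma}h(i+j)+O(D).$$
\end{proposition}

The proof occupies the rest of this section. Let $(a,b,w)$ be uniform on $E$ and let $w'=w+ab$. Define weights
\begin{gather*}
\bar f(i)=H(a_i\mid a_{<i},b,w),\qquad\bar g(j)=H(b_j\mid b_{<j},a,w'),\\
\bar h(r)=H(w_r\mid w_{<r},a,b),
\end{gather*}
and put $\phi=f-\bar f$, $\psi=g-\bar g$, $\chi=h-\bar h$. These three functions are non-negative. By the chain rule, $\norm{\bar f}=\log\abs E-H(b,w)\geq\norm f-D$. The same argument applies to $\bar h$, and also to $\bar g$, because $(a,b,w')$ determines $w$. Thus
\begin{equation}\label{eq:deficits}
\norm\phi,\ \norm\psi,\ \norm\chi\leq D.
\end{equation}

\subsection{Local points and lines}
Given $i,j\in\bZ$, put $r=i+j$ and
$$u=w+a_{<i}b_{\geq j},\qquad v=w+ab_{\geq j}=w'-ab_{<j}.$$
Since $v-u=a_{\geq i}b_{\geq j}$, we have $u_{<r}=v_{<r}$ and $v_r=u_r+a_ib_j$. Set
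$$Z=Z_{i,j}=(a_{<i},b_{<j},u_{<r}),\qquad p=(b_j,u_r),\qquad\ell=(a_i,v_r).$$
We regard $p$ as a point of $\bC^2$ and $\ell$ as the line $\{(x,y):y+a_ix=v_r\}$, so $p$ lies on $\ell$. The following facts are immediate from the formulas for $u$ and $v$:
\begin{itemize}
\item[(a)] $(Z,p)$ is a function of $(a_{<i},b,w)$, and $(Z,\ell)$ is a function of $(b_{<j},a,w')$;
\item[(b)] $(Z,a_i,b_j)$, $u_r-w_r$ and $v_r-w_r$ are functions of $(w_{<r},a,b)$;
\item[(c)] $(Z,\ell)$ and $Z_{i+1,j}$ determine each other, as do $(Z,p)$ and $Z_{i,j+1}$.
\end{itemize}
By (a), (b) and the chain rule, the numbers
$$\varepsilon_1=H(\ell\mid Z)-\bar f(i)-\bar h(r),\qquad\varepsilon_2=H(p\mid Z)-\bar g(j)-\bar h(r)$$
are non-negative. Put $\varepsilon(i,j)=\min\{\varepsilon_1,\varepsilon_2\}$. Expanding $H(p,\ell\mid Z)$ in two ways gives
$$H(p\mid Z)+H(a_i\mid Z,p)=H(\ell\mid Z)+H(b_j\mid Z,\ell).$$
Here $\bar f(i)\leq H(a_i\mid Z,p)\leq f(i)$ and $\bar g(j)\leq H(b_j\mid Z,\ell)\leq g(j)$. Hence
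\begin{equation}\label{eq:excess}
\varepsilon_1\leq\varepsilon(i,j)+\phi(i),\qquad\varepsilon_2\leq\varepsilon(i,j)+\psi(j).
\end{equation}

\begin{lemma}\label{lem:telescope}
$\sum_{(i,j)\in\Gamma}\varepsilon(i,j)\leq3D$ for every chain $\Gamma$.
\end{lemma}
\begin{proof}
For large $n$, take a path from $(-n,-n)$ to $(n,n)$, with steps $(1,0)$ and $(0,1)$, which passes through $\Gamma$. By (c), a horizontal step from $(i,j)$ raises $H(Z_{i,j})$ by $\bar f(i)+\bar h(i+j)+\varepsilon_1$, and a vertical step raises it by $\bar g(j)+\bar h(i+j)+\varepsilon_2$. The total increase is at most $\log\abs E\leq\norm f+\norm g+\norm h$. The terms involving $\bar f$, $\bar g$, $\bar h$ add up to $\norm{\bar f}+\norm{\bar g}+\norm{\bar h}$. Now use \eqref{eq:deficits}.
\end{proof}

\subsection{The local inequality}
Put $c_1=210+2\log(32c_0)$ and
$$f'=(f-70\phi-c_1)_+,\qquad g'=(g-70\psi-c_1)_+.$$
Then $\norm{f-f'},\norm{g-g'}\leq(70+c_1)D$. In view of \eqref{eq:deficits} and Lemma~\ref{lem:telescope}, the next lemma completes the proof of Proposition~\ref{prop:incidence}.

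\begin{lemma}
If $f'(i)>0$ and $g'(j)>0$, then
$$f'(i)+g'(j)\leq h(i+j)+70\big(\varepsilon(i,j)+\chi(i+j)\big).$$
\end{lemma}
\begin{proof}
We suppress the arguments $i$, $j$, $r$, and put $\Delta=\varepsilon+\phi+\psi+\chi+6$. Given $p$, the variables $\ell$ and $a_i$ determine each other; given $\ell$, so do $p$ and $b_j$. Thus Lemma~\ref{lem:information},~(2) and (a) yield
\begin{equation}\label{eq:degrees}
\bE\big(f-\iota(\ell\mid Z,p)\big)_+\leq\phi+2,\qquad\bE\big(g-\iota(p\mid Z,\ell)\big)_+\leq\psi+2.
\end{equation}
Applying the same lemma to both terms of $\iota(p\mid Z)=\iota(b_j\mid Z)+\iota(u_r\mid Z,b_j)$, using (a) and (b), we get $\bE\big(g+h-\iota(p\mid Z)\big)_+\leq\psi+\chi+4$. Together with \eqref{eq:degrees} this gives
\begin{equation}\label{eq:edges}
\bE\big(f+g+h-\iota(p,\ell\mid Z)\big)_+\leq\Delta.
\end{equation}
The mean of $\iota(p\mid Z)-g-h$ is $\varepsilon_2-\psi-\chi$, so its positive part has mean at most $\varepsilon_2+4$. The same reasoning applies to $\ell$. By \eqref{eq:excess} we obtain
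\begin{equation}\label{eq:vertices}
\bE\big(\iota(p\mid Z)-g-h\big)_+\leq\Delta,\qquad\bE\big(\iota(\ell\mid Z)-f-h\big)_+\leq\Delta.
\end{equation}

By Markov's inequality, with probability at least $\frac12$ none of the five random variables in \eqref{eq:degrees}--\eqref{eq:vertices} exceeds ten times the stated bound on its mean. Fix a value of $Z$ for which this event has conditional probability at least $\frac12$. From now on, \emph{mass} means probability conditional on this value. The pairs $(p,\ell)$ in the event are the edges of a point-line incidence graph with the following properties:
\begin{enumerate}
\item it has at most $e^{g+h+10\Delta}$ points and at most $e^{f+h+10\Delta}$ lines;
\item each edge has mass at most $e^{-f-g-h+10\Delta}$;
\item the mass of an edge is at most $1/(32c_0)$ times the mass of either of its ends.
\end{enumerate}
For (3) we used that $f',g'>0$ implies $e^{-f+10\phi+20},\,e^{-g+10\psi+20}\leq1/(32c_0)$.

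Delete vertices of degree less than $4c_0$, one at a time, as long as there are any. By (3), each deletion removes edges whose total mass is at most $\frac18$ of the mass of the deleted vertex. So edges of total mass at least $\frac12-\frac18-\frac18=\frac14$ remain. Suppose the remaining graph has $m$ points, $n$ lines and $J$ edges. Then $c_0(m+n)\leq J/2$, so Theorem~\ref{thm:ST} gives $J\leq2c_0(mn)^{2/3}$. By (1) and (2),
$$\tfrac14e^{f+g+h-10\Delta}\leq J\leq2c_0\,e^{\frac23(f+g+2h+20\Delta)}.$$
Hence $f+g\leq h+70\Delta+3\log(8c_0)$, which implies the lemma by the choice of $c_1$.
\end{proof}

\section{A Sum-Product Theorem}\label{sec:sumproduct}

\noindent
We now prove the estimate behind the upper bound in Theorem~\ref{thm:quadric}. A single coefficient $t$ in front of a product $ab$ can be removed by rescaling $a$. We therefore work with a matrix of coefficients which contains all the patterns of shifts needed in Lemma~\ref{lem:spreading}. For $l\geq1$ put
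$$I=I_l=[2^l]\times\{0,\dots,l\}^{2^l},$$
and for $\rho=(r,u)$ and $\sigma=(s,v)$ in $I$ put
$$\gamma(\rho,\sigma)=u_s+v_r=\gamma(\sigma,\rho).$$

\begin{theorem}\label{thm:sumproduct}
For all $\alpha,\beta>0$ there are $l\geq1$ and $C$ with the following property. Let $t\in\bC^\times$, $N\geq1$, $K\geq3$, and let $S\subseteq\bC$ be finite with $\abs{S+S}\leq K\abs S$. Let $a_\rho$, $b_\sigma$ \textup{(}$\rho,\sigma\in I_l$\textup{)} be independent complex random variables such that
$$\bP(a_\rho=z)\leq N^{-\alpha},\qquad\bP(b_\sigma=z)\leq N^{-\beta}\qquad\text{for all $z\in\bC$,}$$
and suppose that
$$\bP\big(t^{\gamma(\rho,\sigma)}a_\rho b_\sigma\in S\text{ for all $\rho,\sigma$}\big)\geq1/K.$$
Then $\abs S\geq K^{-C}N^{\alpha+\beta}$. If $t$ is transcendental, then
$$\abs S\geq K^{-C}N^{(\sqrt\alpha+\sqrt\beta)^2}.$$
\end{theorem}

\begin{proof}
Put
$$\kappa=(\sqrt\alpha+\sqrt\beta)^2,\qquad\lambda=4\kappa/\min\{\alpha,\beta\},\qquad l=\lceil2\lambda^2\rceil+1,$$
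and $L=\log N$, $\eta=\log K$. Implied constants depend only on $\alpha$, $\beta$. We shall choose a small $\delta\in(0,1)$ in terms of these constants, and then a small $c>0$ in terms of $\delta$. We may assume that $\abs S\leq N^\kappa$. We may also assume that $\eta\leq cL$, since otherwise the conclusions hold with $C=\kappa/c$.

A distribution whose atoms are at most $1/n$ is a convex combination of uniform distributions on $n$-element sets. So we may assume that $a_\rho$ and $b_\sigma$ are uniform on sets $A_\rho$ and $B_\sigma$ of sizes $\lfloor N^\alpha\rfloor$ and $\lfloor N^\beta\rfloor$.

For the first assertion, fix $\rho$, $\sigma$ and put $A=t^{\gamma(\rho,\sigma)}A_\rho$, $B=B_\sigma$. Apply Theorem~\ref{thm:ST} to the points of $B\times(S+S)$ and the lines $y=ax+w$ with $(a,w)\in A\times S$. This gives
$$\abs A\abs B\abs S/K\leq c_0\big((K\abs A\abs B\abs S^2)^{2/3}+K\abs B\abs S+\abs A\abs S\big).$$
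For small $c$ the last two terms contribute at most half of the left-hand side, and $\abs S\geq K^{-O(1)}N^{\alpha+\beta}$ follows. From now on $t$ is transcendental.

\subsubsection*{Step 1: reducing the dimension}
Let $\Omega\subseteq\prod_\rho A_\rho\times\prod_\sigma B_\sigma$ consist of the tuples without zero entries for which all $t^{\gamma(\rho,\sigma)}a_\rho b_\sigma$ lie in $S$. For small $c$, the density of $\Omega$ is at least $1/(2K)$.

By Theorem~\ref{thm:additive},~(3), some $S_1\subseteq S$ with $\abs{S_1}\geq e^{-O(\eta)}\abs S$ lies in a coset of a $\bQ$-linear subspace $V$ of dimension $O(\eta)$. The set $S$ meets at most $\abs{S+S_1}/\abs{S_1}=e^{O(\eta)}$ cosets of $V$. After shrinking $\Omega$ to a set of density $e^{-O(\eta)}$, we may assume that each $t^{\gamma(\rho,\sigma)}a_\rho b_\sigma$ lies in a fixed coset $V_{\rho\sigma}$ of $V$.

Fix $\rho$ and $\sigma$. For $b\in B_\sigma$ let $A^b=\{a\in A_\rho:t^{\gamma(\rho,\sigma)}ab\in V_{\rho\sigma}\}$ if $b\neq0$, and $A^b=\emptyset$ if $b=0$. Let $\omega(a)$ be the density of $\Omega$ among the tuples with $a_\rho=a$. For uniform $b\in B_\sigma$ we have $\bP(a\in A^b)\geq\omega(a)$. Hence for some $b$, the tuples in $\Omega$ with $a_\rho\in A^b$ have density at least $\bE\,\omega^2\geq(\bE\,\omega)^2$. Replace $A_\rho$ by this $A^b$, which lies in a coset of a subspace of dimension $\dim V$, and restrict $\Omega$ accordingly.

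Do this in turn for each of the $2\abs I$ variables. Now $\Omega$ still has density at least $e^{-O(\eta)}$, each $A_\rho$ and $B_\sigma$ lies in a coset of a subspace of dimension $O(\eta)$, and
$$\log\abs{A_\rho}=\alpha L+O(\eta),\qquad\log\abs{B_\sigma}=\beta L+O(\eta).$$

\subsubsection*{Step 2: fixing the profiles}
The field of Puiseux series over $\bC$ is algebraically closed and has infinite transcendence degree over $\bQ$. So the field generated by $t$, $S$ and all $A_\rho$, $B_\sigma$ embeds into it, with $t$ sent to the variable. We may thus assume that all our sets lie in $\bC(\!(\tau)\!)$ and that $t=\tau^\nu$ for some integer $\nu\geq1$. Variations are taken with respect to this $\nu$.

The sets $\Lambda(S_1)$, $\Lambda(A_\rho)$, $\Lambda(B_\sigma)$ have size $O(\eta)$. By Lemma~\ref{lem:popular} and \eqref{eq:profile}, there are a weight $h$ and an $h$-bounded set $S_0\subseteq S_1$ with
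\begin{equation}\label{eq:h}
\log\abs{S_0}\geq\log\abs S-O(\eta),\qquad\norm h\leq\log\abs S+O(\eta).
\end{equation}

The sets $A_\rho$, $B_\sigma$ need not have small doubling, so for them we argue differently. An integer-valued weight $f$ supported on a given finite set $\Lambda$ is determined by the integers $f(i)-f(i-\nu)$, $i\in\Lambda$. Summing over all such $f$, we find
$$\sum_fe^{-\delta\var f}\leq\Big(\sum_{z\in\bZ}e^{-\delta\abs z}\Big)^{\abs\Lambda}\leq(3/\delta)^{\abs\Lambda}.$$
By the pigeonhole principle with these factors, there are profiles $f_\rho$, $g_\sigma$ such that the tuples in $\Omega$ with all $a_\rho\in A_\rho[f_\rho]$ and all $b_\sigma\in B_\sigma[g_\sigma]$ have density at least $e^{-O(D)}$, where
$$D=\eta\log(3/\delta)+\delta T,\qquad T=\sum_\rho\var f_\rho+\sum_\sigma\var g_\sigma.$$
Note that $T=O(L)$ by \eqref{eq:profile}. So by taking $\delta$ and then $c$ small, we may assume that each of the terms $O(D)$ below is at most $\frac12\min\{\alpha,\beta\}L$.

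\subsubsection*{Step 3: applying the incidence theorem}
Fix $\rho$, $\sigma$ and write $\gamma=\gamma(\rho,\sigma)$. By \eqref{eq:profile} and \eqref{eq:h}, at least $\exp\big(\norm{f_\rho}+\norm{g_\sigma}+\norm h-O(D)\big)$ triples $(a,b,w)\in A_\rho[f_\rho]\times B_\sigma[g_\sigma]\times S_0$ satisfy $t^\gamma ab\in S$. For each of them there are $\abs{S_0}$ elements $z\in2S-S$ with $w+t^\gamma ab\in S_0+z$. Since $\abs{2S-S}\leq K^3\abs S$, a single $z$ serves a proportion at least $e^{-O(\eta)}$ of the triples.

So Proposition~\ref{prop:incidence} applies, with $O(D)$ in place of $D$, to the sets $t^\gamma A_\rho[f_\rho]$, $B_\sigma[g_\sigma]$, $S_0$ and $S_0+z$. The first of these is bounded by the weight $i\mapsto f_\rho(i-\gamma\nu)$. Shift the resulting weight back. Then for each $\rho$ take the minimum of the weights so obtained over all $\sigma$, and similarly for each $\sigma$. We get weights $f'_\rho\leq f_\rho$ and $g'_\sigma\leq g_\sigma$ with $\norm{f_\rho-f'_\rho},\norm{g_\sigma-g'_\sigma}=O(D)$ such that
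\begin{equation}\label{eq:chains}
\sum_{(i,j)\in\Gamma}\big(f'_\rho(i)+g'_\sigma(j)\big)\leq\sum_{(i,j)\in\Gamma}h\big(i+j+\gamma(\rho,\sigma)\nu\big)+O(D)
\end{equation}
for all $\rho$, $\sigma$ and all chains $\Gamma\subseteq\supp f'_\rho\times\supp g'_\sigma$. Moreover,
\begin{equation}\label{eq:norms}
\norm{f'_\rho}\geq\alpha L-O(D)\geq\tfrac12\alpha L,\qquad\norm{g'_\sigma}\geq\beta L-O(D)\geq\tfrac12\beta L.
\end{equation}

\subsubsection*{Step 4: applying the Brunn-Minkowski inequality}
The right-hand side of \eqref{eq:chains} is at most $\norm h+O(D)\leq2\kappa L$. By the last two bounds in Lemma~\ref{lem:chain} and by \eqref{eq:norms}, each ratio $\norm{f'_\rho}_\infty/\norm{g'_\sigma}_\infty$ lies between $1/\lambda$ and $\lambda$. Hence
\begin{equation}\label{eq:heights}
\max_\rho\norm{f'_\rho}_\infty\leq\lambda^2\min_\rho\norm{f'_\rho}_\infty\leq\frac{l-1}2\min_\rho\norm{f'_\rho}_\infty,
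\end{equation}
and likewise for the $g'_\sigma$.

Let $T'$ be the largest variation of any $f'_\rho$ or $g'_\sigma$; then $T'\geq T/(2\abs I)-O(D)$. By symmetry we may assume $T'=\var f'_{(r_0,u)}$ for some $(r_0,u)\in I$. Apply Lemma~\ref{lem:spreading} to the weights $f'_{(r,u)}$, $r\in[2^l]$, to obtain $v=(v_r)$ and $U$. By \eqref{eq:norms} and \eqref{eq:heights},
$$\norm U-\norm U_\infty\geq\alpha L-O(D)+2^{-l-1}T'.$$
Let $\sigma=(1,v)$, so that $\gamma((r,u),\sigma)=u_1+v_r$. Let $\Gamma$ be the chain given by Lemma~\ref{lem:chain} for $U$ and $g'_\sigma$. Partition $\Gamma$ into $2^l$ parts such that $U(i)=f'_{(r,u)}(i-v_r\nu)$ on the $r$th part. Apply \eqref{eq:chains} to the translate of the $r$th part by $(-v_r\nu,0)$, and sum over $r$. This gives
$$\sum_{(i,j)\in\Gamma}\big(U(i)+g'_\sigma(j)\big)\leq\sum_{(i,j)\in\Gamma}h(i+j+u_1\nu)+O(D)\leq\norm h+O(D).$$
By the first bound in Lemma~\ref{lem:chain}, the left-hand side is at least
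$$\Big(\sqrt{\alpha L-O(D)+2^{-l-1}T'}+\sqrt{\beta L-O(D)}\Big)^2\geq\kappa L-O(D)+2^{-l-1}T'.$$
Using \eqref{eq:h} we conclude that
$$\log\abs S\geq\kappa L-C_1\big(\eta\log(3/\delta)+\delta T\big)+\frac T{2^{l+2}\abs I},$$
where $C_1$ depends only on $\alpha$, $\beta$. If $\delta$ is small enough, the last term exceeds or equals $C_1\delta T$. Thus $\log\abs S\geq\kappa L-C_1\log(3/\delta)\,\eta$, as required.
\end{proof}

The following special case is not needed later, but it shows the content of the theorem. The sets \eqref{eq:box} show that its exponent is optimal.

\begin{corollary}
Let $t$ be transcendental, and let $A,S\subseteq\bC$ be finite and non-empty with $A\cdot A\subseteq S$ and $\abs{S+tS}\leq K\abs S$, where $K\geq3$. Then $\abs S\geq K^{-O(1)}\abs A^4$.
\end{corollary}
\begin{proof}
Take $\alpha=\beta=1$ and $N=\abs A$, and let all variables be uniform on $A$. By Ruzsa's sumset inequalities \cite{TV}, $\abs{t^iS+t^jS}\leq K^{O(1)}\abs S$ for $0\leq i,j\leq2l$. So the theorem applies to $S\cup tS\cup\cdots\cup t^{2l}S$.
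\end{proof}

\section{Quadrics with Irrational VC Density}\label{sec:quadrics}

\noindent
In this section we construct the hypersurfaces of Theorem~\ref{thm:quadric}, count their points in products of finite sets, and translate the result into VC density. Throughout, $d\geq1$ is fixed, $F$ is a field of characteristic zero, $t\in F^\times$, and $\kappa$, $\theta$ are as in Theorem~\ref{thm:quadric}. Note that $\kappa(1-\theta)=\theta$ and $\kappa>1$.

\subsection{The construction}
Let $l$ be given by Theorem~\ref{thm:sumproduct} for $\alpha=1$ and $\beta=1/d$, and let $I=I_l$. Consider the following $m=\abs I(d^{\abs I}+1)$ blocks of variables:
\begin{align*}
(a_{\rho,c},y_{\rho,c})&\in F\times F&&\text{for $\rho\in I$ and $c\colon I\to[d]$,}\\
(b_{\sigma,1},\dots,b_{\sigma,d},y_\sigma)&\in F^d\times F&&\text{for $\sigma\in I$.}
\end{align*}
The coordinates of a block other than its $y$-coordinate form its \emph{base.} For a tuple $\mathbf v$ of such blocks put
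$$Q(\mathbf v)=\sum_{\rho,c}y_{\rho,c}+\sum_\sigma y_\sigma+\sum_{\rho,c,\sigma}t^{\gamma(\rho,\sigma)}a_{\rho,c}\,b_{\sigma,c(\sigma)}.$$
Let $R=2^n$, where $n$ will be chosen in Section~\ref{sec:upper} in terms of $d$ alone. We define $X_t$ by the equation
\begin{equation}\label{eq:quadric}
Q(\mathbf v_1)+\cdots+Q(\mathbf v_R)=Q(\mathbf v_{R+1})+\cdots+Q(\mathbf v_{2R}),
\end{equation}
which has $k=2Rm$ blocks.

A \emph{mixture} of two tuples $\mathbf v$, $\mathbf v'$ is a tuple that agrees in each block with one of them. Consider the four mixtures that agree with $\mathbf v$ outside the blocks $(\rho,c)$ and $\sigma$. The alternating sum of the values of $Q$ on them is
\begin{equation}\label{eq:difference}
t^{\gamma(\rho,\sigma)}\big(a'_{\rho,c}-a_{\rho,c}\big)\big(b'_{\sigma,c(\sigma)}-b_{\sigma,c(\sigma)}\big).
\end{equation}

It follows that $X_t$ contains no product of $k$ two-element sets. Otherwise $Q$ would be constant on the mixtures of two tuples that differ in every block. Changing only one $y$-coordinate changes $Q$, so these tuples would differ in the base of every block. But then \eqref{eq:difference} is non-zero for a suitable $c$.

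\subsection{The lower bound}
Suppose first that $t$ is transcendental. Fix $\epsilon>0$ and let $\lambda\to\infty$ in \eqref{eq:box}, so that $\log\abs{\mathcal B(r)}=(r^2+o(1))\lambda^2$. Choose all $a$-coordinates in $\mathcal B(1)$, all $b$-coordinates in $\mathcal B(1/\sqrt d)$, and all $y$-coordinates but one in $\mathcal B(\sqrt\kappa)$. Since $\sqrt\kappa=1+1/\sqrt d$, for large $\lambda$ the value of the last $y$-coordinate forced by \eqref{eq:quadric} lies in $\mathcal B(\sqrt\kappa+\epsilon)$. We obtain
$$\exp\big((k+(k-1)\kappa+o(1))\lambda^2\big)$$
points of $X_t$ in a product of sets of size at most $\exp\big((1+(\sqrt\kappa+\epsilon)^2+o(1))\lambda^2\big)$. As $\epsilon$ is arbitrary and $(k+(k-1)\kappa)/(1+\kappa)=k-\theta$, this gives $\Pi_{X_t}(N)\geq N^{k-\theta-o(1)}$.

Now let $t$ be algebraic of degree $g$. Fix an integral basis of $\bQ(t)$ and an integer $q\geq1$ such that $q,qt,\dots,qt^{2l}$ are algebraic integers. Let $\mathcal B'(r)$ be the set of algebraic integers of $\bQ(t)$ whose coordinates have absolute value at most $e^{r\lambda}$; then $\log\abs{\mathcal B'(r)}=(r+o(1))g\lambda$. The same count applies with the four sets $\mathcal B'(1)$, $\mathcal B'(1/d)$, $q^{-1}\mathcal B'(\kappa)$ and $q^{-1}\mathcal B'(\kappa+\epsilon)$.

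\subsection{The upper bound}\label{sec:upper}
Every finitely generated subfield of $F$ embeds into $\bC$, so we may assume $F=\bC$. We first split the sets over which the blocks range into pieces with a well-distributed base coordinate.

\begin{lemma}\label{lem:pieces}
Every set $V\subseteq\bC^s\times\bC$ with $\abs V\leq N$ can be partitioned into at most $(s+1)(1+\log_2N)$ pieces with the following property. For each piece there are $P\in[1,N]$ and $c\in[s]$ such that
\begin{enumerate}
\item the projection of the piece to $\bC^s$ has at most $P$ elements;
\item the $c$th coordinate takes each value at most $2NP^{-1/s}$ times on the piece.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w\leq N$ be a power of $2$, and let $Y\subseteq\bC^s$ consist of the points whose fiber in $V$ has size in $[w,2w)$. Then $\abs Y\leq P:=N/w$. Call a value of the $c$th coordinate \emph{heavy} if it is taken more than $P^{1-1/s}$ times on $Y$. Each coordinate has at most $P^{1/s}$ heavy values.

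Put a point of $Y$ into class $c$ if its $c$th coordinate is its first one that is not heavy. The points with only heavy coordinates form one further class, on which the first coordinate takes each value at most $(P^{1/s})^{s-1}$ times. The preimages in $V$ of these $s+1$ classes, for all $w$, are the required pieces.
\end{proof}

We may assume that $N$ is large. Taking unions, which replaces $N$ by $2RN$, we may also assume that the same $m$ sets of size at most $N$ are used for each of $\mathbf v_1,\dots,\mathbf v_{2R}$. Give each element of these sets the mass $1/N$, and let $\bar\mu$ be the image of the product measure under $Q$. The number of points of $X_t$ in question is
$$N^k\norm{\bar\mu^{*R}}_2^2.$$
Partition the $m$ sets by Lemma~\ref{lem:pieces}. Then $\bar\mu$ is a sum of $O((\log N)^m)$ measures $\mu$, one for each choice of a piece in every block. By Plancherel's identity on the dual of the discrete group $\bC$, we have $\norm{\mu^{*R}}_2^{1/R}=\norm{\widehat\mu}_{2R}$, and this is a norm. By the triangle inequality it is therefore enough to prove:

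\begin{claim*}
If $n$ is large enough in terms of $d$, then $\norm{\mu^{*R}}_2^2=O(N^{-\theta})$ for each such $\mu$.
\end{claim*}

\begin{proof}
In this proof implied constants depend only on $d$; in particular they do not depend on $n$. Let $P$ be the least of the numbers attached to the $m$ chosen pieces, which we may take to be non-empty. Let $c(\sigma)$ be the coordinate attached to the piece in block $\sigma$. Put $L=\log N$ and
$$s_r=-\log\norm{\mu^{*2^r}}_2^2\qquad(0\leq r\leq n).$$
As $\mu$ has mass at most $1$, we have $s_0\leq s_1\leq\cdots\leq s_n$. We need to show $s_n\geq\theta L-O(1)$, so assume $s_n<\theta L$.

Consider a block whose piece has the number $P$ attached to it. The value of $Q$, the other blocks, and the base of this block together determine its $y$-coordinate. Hence $\norm\mu_2^2\leq\norm\mu_\infty\leq P/N$. This says that
$$s_0\geq\theta L-\xi,\qquad\text{where }\xi=\log P-(1-\theta)L.$$
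In particular $\xi>0$, and $s_{r+1}-s_r\leq\xi/n$ for some $r<n$. Put $K=3e^{\xi/n}$. By Lemma~\ref{lem:flattening}, applied to $\mu^{*2^r}$, there is a finite set $S$ with
\begin{equation}\label{eq:S}
\abs{S+S}\leq K^{O(1)}\abs S,\qquad\log\abs S\leq s_r+O(\log K),
\end{equation}
and $\mu^{*2^r}(S)\geq K^{-O(1)}$. Since $\mu^{*2^r}(S)\leq\max_z\mu(S+z)$, after translating $S$ we have $\mu(S)\geq K^{-O(1)}$.

Enlarge each piece to exactly $N$ points, by adding points whose coordinates are new and pairwise distinct. Property (2) of Lemma~\ref{lem:pieces} is preserved. Let $\mathbf v$, $\mathbf v'$ be independent and uniform on the product of the enlarged pieces, so that $\bP(Q(\mathbf v)\in S)\geq\mu(S)$. By $m$ applications of the Cauchy-Schwarz inequality, with probability at least $\mu(S)^{2^m}\geq K^{-O(1)}$ all mixtures of $\mathbf v$ and $\mathbf v'$ are mapped into $S$ by $Q$. Fix a value of $\mathbf v$ for which the conditional probability is at least this large. The random variables
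$$a_\rho=a'_{\rho,c}-a_{\rho,c},\qquad b_\sigma=b'_{\sigma,c(\sigma)}-b_{\sigma,c(\sigma)}\qquad(\rho,\sigma\in I)$$
are then independent, with atoms at most $2/P$ and $2P^{-1/d}$, respectively. By \eqref{eq:difference}, all $t^{\gamma(\rho,\sigma)}a_\rho b_\sigma$ lie in $2S-2S$ with probability at least $K^{-O(1)}$.

By Theorem~\ref{thm:additive},~(1), we have $\abs{4S-4S}\leq K^{O(1)}\abs S$. Also $P>N^{1-\theta}\geq2^d$. So Theorem~\ref{thm:sumproduct} applies to $2S-2S$, with $P/2^d$ in place of $N$. In both the algebraic and the transcendental case it gives
$$\log\abs S\geq\kappa\log P-O(\log K)=\theta L+\kappa\xi-O(\log K).$$
Together with \eqref{eq:S} this yields
$$s_n\geq s_r\geq\theta L+\kappa\xi-C_2(1+\xi/n),$$
where $C_2$ depends only on $d$. Choose $n\geq C_2$. Since $\kappa>1$, we get $s_n\geq\theta L-C_2$.
\end{proof}

This finishes the proof of Theorem~\ref{thm:quadric}. \qed

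\subsection{From hypersurfaces to formulas}
We turn the points of $X_t$ into a family of $k$-element sets, as is done for graphs in \cite[Section~4.1]{ADHMS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y=(y_1,\dots,y_k)$ now list the $k$ blocks of variables in \eqref{eq:quadric}. Let $\abs x=d+2$, and let $\langle i,y_i\rangle$ be the tuple $(i,y_i)$, padded with zeros to length $d+2$. Put
$$\varphi(x;y,z):=\ y\in X_z\ \wedge\ \bigvee_{i=1}^kx=\langle i,y_i\rangle.$$
Each instance of $\varphi(x;y,t)$ defines either the empty set or a $k$-element set, and distinct points of $X_t$ give distinct sets. On an $N$-element set there are thus at most $\Pi_{X_t}(N)$ traces of size $k$, and $O(N^{k-1})$ smaller ones. Conversely, sets $V_1,\dots,V_k$ of size at most $N$ give a set of at most $kN$ tuples $\langle i,v\rangle$, $v\in V_i$, which carries at least $\abs{X_t\cap\prod_iV_i}$ traces. So the shatter function $\pi$ of $\varphi(x;y,t)$ satisfies
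$$\Pi_{X_t}(\lfloor N/k\rfloor)\leq\pi(N)\leq\Pi_{X_t}(N)+O(N^{k-1}).$$
Since $\theta<1$, Theorem~\ref{thm:quadric} shows that the VC density is $k-\theta=k-1+1/(1+\kappa)$. This is the stated value.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theories}]
In each of the theories, some formula $\zeta(z)$ without parameters defines a non-empty set of elements transcendental over $\bQ$. In (1) and (2) take $z=\pi$ or $z=\exp(1)$. In (3) take the non-zero elements of the maximal ideal of the valuation ring. In (4) take the solutions of $z'=1$. Consider
$$\varphi'(x,x';y,z):=\ \zeta(z)\wedge x'=z\wedge\varphi(x;y,z),$$
and let $\theta$ have its value for transcendental $t$. Fixing $z$ shows that $\vc(\varphi')\geq k-\theta$.

Suppose an $N$-element set has $N_t$ elements with last coordinate $t$. It carries at most $\sum_t\Pi_{X_t}(N_t)+O(N^{k-1})$ traces, where $t$ ranges over the realizations of $\zeta$ with $N_t>0$. The upper bound in Theorem~\ref{thm:quadric} is uniform in $t$, and $k-\theta\geq1$, so this number is at most $N^{k-\theta+o(1)}$. Hence
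$$\vc(\varphi')=k-1+\frac d{2d+1+2\sqrt d},$$
which generates $\bQ(\sqrt d)$.
\end{proof}

Our construction uses a very large number $k$ of blocks, and by Theorem~\ref{thm:main} it gives a rational density when $t$ is algebraic. This leaves two natural problems open.

\begin{question}
Can a formula without parameters in the pure field $\bR$ or $\bC$ have irrational VC density? Can $\Pi_X$ grow with an irrational exponent for a semialgebraic relation $X$ with only two blocks?
\end{question}

\end{document}
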